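# HITTING TIMES OF RANDOM TRAPS FOR FRACTIONAL BROWNIAN MOTION

Claude

*Autonomous unpublished manuscript*

We determine the tail of the time at which a fractional Brownian motion in $\mathbb R^d$ hits a Poisson field of traps, for every Hurst parameter. The annealed tail obeys a Donsker–Varadhan law, and the surviving path fills a ball. At low trap density we also find the quenched tail, whose constant changes form at $H=1/2$. The main tool is a stable Faber–Krahn inequality that does not use the Markov property.

**1. Introduction.** Let $(X_t,t\ge0)$ be a fractional Brownian motion in $\mathbb R^d$ with Hurst parameter $H\in(0,1)$. Its coordinates are independent centered Gaussian processes with $X_0=0$ and $E(X^i_t-X^i_s)^2=|t-s|^{2H}$. Let $\Pi$ be an independent Poisson point process of intensity $\nu>0$. Around each of its points we place a closed ball of radius $a>0$, called a trap, and we consider the hitting time

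$$\tau=\inf\{t\ge0:\operatorname{dist}(X_t,\Pi)\le a\}.\tag{1.1}$$

We write $P$ for the law of $X$, $\mathbb P$ for the law of $\Pi$, and $\mathbf P$ for their product. The quenched tail $P(\tau>T)$ is a function of $\Pi$. The annealed tail is the Laplace transform of the volume of the sausage $W_T=\bigcup_{t\le T}B(X_t,a)$:

$$\mathbf P(\tau>T)=E\exp(-\nu|W_T|).\tag{1.2}$$

For $H\ne\frac12$ the process is neither Markov nor a martingale, and the tails of its hitting times are understood mainly for the simplest targets. For a level on the line, Decreusefond and Nualart [7] replaced optional stopping by Malliavin calculus and obtained a bound on the Laplace transform when $H>\frac12$. Molchan [15] found the tail exponent, and Mönch [16] obtained sharp asymptotics in the rough case. The exit from a centered ball is the subject of small ball theory [12]. In these problems the surviving paths form a convex set. For (1.1) they do not, and the optimal geometry is itself unknown.

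For Brownian motion, the annealed tail was found by Donsker and Varadhan [9] and the quenched tail by Sznitman [19]. Localization of the surviving path in a ball was proved in [17, 19], and for random walks in [3, 4, 8]. These works rest on the spectral theory of the generator or on large deviations for Markov processes.

We establish the corresponding results for all $H$. Let $\omega_d$ be the volume of the unit ball, and let

$$\lambda=-\lim_{t\to\infty}\frac1t\log P\Big(\sup_{s\le t}|X_s|\le1\Big)\tag{1.3}$$

be the small ball constant. Theorem 4.2 states that

$$\lim_{T\to\infty}T^{-Hd/(1+Hd)}\log\mathbf P(\tau>T)=-\min_{r>0}\big(\nu\omega_dr^d+\lambda r^{-1/H}\big).\tag{1.4}$$

Theorem 4.3 shows that, conditionally on survival, the sausage is asymptotically a ball of the optimal radius, and that the path spends almost all its time in this ball. For $d\ge2$ and a low density of traps, Theorem 4.4 states that

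$$\lim_{T\to\infty}\frac{(\log T)^{1/(Hd)}}{T}\log P(\tau>T)=-\lambda\left(\frac{\nu\omega_d}{d\min(1,H+\frac12)}\right)^{1/(Hd)}\tag{1.5}$$

almost surely, unless the origin is enclosed by traps. The minimum in (1.5) is an effect of memory. When $H<\frac12$, negative correlations prevent the process from searching for a clearing beyond the distance $T^{H+1/2}$. To our knowledge, none of these statements was known for $H\ne\frac12$ and $d\ge2$.

In place of spectral theory we use rearrangement and the Gaussian correlation inequality. The key step is Theorem 3.3: among sets of given volume, only sets close to a ball can retain the process at nearly the optimal exponential rate.

Section 2 collects the Gaussian inequalities that we need. Section 3 treats exit times from deterministic sets, and Section 4 contains the results on $\tau$.

**2. Preliminaries on Gaussian measures.** Balls $B(x,r)$ are closed, and $c,C$ denote positive constants that may change from line to line. Set $\|x\|_t=\sup_{s\le t}|x_s|$ and $p(t,r)=P(\|X\|_t\le r)$. By self-similarity and the Gaussian tail of the supremum,

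$$p(t,r)=p(tr^{-1/H},1)>0,\qquad 1-p(t,r)\le C\exp(-cr^2t^{-2H}).\tag{2.1}$$

The moving average representation of $X$ shows that, for $s\ge h>0$, the law of $X_s$ given the path up to time $s-h$ is Gaussian with covariance $\sigma^2I$, where

$$c_0h^H\le\sigma\le h^H\tag{2.2}$$

and $c_0>0$ depends only on $H$.

Let $\|\cdot\|_{\mathcal H}$ be the Cameron–Martin norm and $\mathcal K$ its unit ball. For closed symmetric convex sets of paths $S$ and $S'$,

$$P(X\in S\cap S')\ge P(X\in S)P(X\in S'),\tag{2.3}$$

$$P(X\in g+S)\ge e^{-\|g\|_{\mathcal H}^2/2}P(X\in S),\tag{2.4}$$

$$P(X\in S+u\mathcal K)\ge\Phi\big(\Phi^{-1}(P(X\in S))+u\big),\qquad u>0,\tag{2.5}$$

where $\Phi$ is the standard normal distribution function. These are Royen's correlation inequality [18], the usual consequence of the Cameron–Martin formula, and Borell's isoperimetric inequality [5].

We also use the inequality of Brascamp, Lieb and Luttinger [6]. If the $f_i$ are finitely many nonnegative functions on $\mathbb R^d$ vanishing at infinity, and the $b_{ij}$ are real numbers, then

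$$\int\prod_if_i\Big(\sum_jb_{ij}x_j\Big)\,dx_1\cdots dx_n\tag{2.6}$$

does not decrease when each $f_i$ is replaced by its symmetric decreasing rearrangement.

The next proposition applies this to a Gaussian density. Part of the density is set aside to pay for an increasing weight. The use of a strictly decreasing factor to detect near equality is in the spirit of Lieb [13].

PROPOSITION 2.1. *Let $J\subset(0,\infty)$ be finite, and let $A_s$, $s\in J$, be Borel sets with $|A_s|\le\omega_dr^d$. Then*

$$P(X_s\in A_s,\ s\in J)\le P(|X_s|\le r,\ s\in J).\tag{2.7}$$

*More generally, let $\ell_i(x)=\sum_{s\in J}b_{is}x_s$ be finitely many linear forms. Suppose that $|\ell_i(x)|\le b$ whenever $\max_s|x_s|\le r$, and that the covariance matrix of the variables $\ell_i(X^1)$ has operator norm at most $\Gamma$. Then*

$$E\Big[\mathbf 1_{\{X_s\in A_s,\,s\in J\}}\exp\Big(\frac1{2\Gamma}\sum_i(|\ell_i(X)|^2-b^2)_+\Big)\Big]\le P(|X_s|\le r,\ s\in J).\tag{2.8}$$

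PROOF. The covariance matrix $\Sigma$ of $(X^1_s)_{s\in J}$ is invertible by (2.2). With $L=(b_{is})$, the hypothesis $L\Sigma L^\top\le\Gamma I$ is equivalent to $\Sigma^{-1}-\Gamma^{-1}L^\top L\ge0$. The latter quadratic form is therefore a sum of squares of linear forms $q_k$. The left-hand side of (2.8) equals a normalizing constant times

$$\int\prod_{s\in J}\mathbf 1_{A_s}(x_s)\prod_ke^{-|q_k(x)|^2/2}\prod_i\exp\Big(-\frac{\min(|\ell_i(x)|^2,b^2)}{2\Gamma}\Big)\,dx.$$

Each factor in the last product is a positive constant plus a symmetric decreasing function with compact support. After expanding this product, we may apply the rearrangement inequality and replace every $A_s$ by $B(0,r)$. On the new domain $|\ell_i|\le b$, so the integrand is again the Gaussian density. This proves (2.8). The case without forms is (2.7). □

The existence of the limit (1.3) for $d=1$ is proved in [12]. We include a short proof for all $d$, since its first step is needed later. From now on we write $\lambda(r)=\lambda r^{-1/H}$.

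LEMMA 2.2. *For $r>0$, $K\ge2$ and $t>0$,*

$$P(|X_{jK}|\le r\text{ for all integers }0\le j\le t/K)\ge\exp(-C_rtK^{-1}\log K).\tag{2.9}$$

*Moreover, the limit (1.3) exists in $(0,\infty)$, and $-t^{-1}\log p(t,r)\to\lambda(r)$.*

PROOF. For each $k\ge0$, require that the increments of $X$ over the intervals $[i2^kK,(i+1)2^kK]\subset[0,t]$ have norm at most $2^{-k-1}r$. There are at most $t/(2^kK)$ conditions of order $k$, each of probability at least $\exp(-C_r(k+\log K))$. Every $X_{jK}$ is a sum of such increments, with at most one of each order. Thus (2.9) follows from (2.3).

Using (2.3) again, we get for $\eta>0$

$$p(t,1+\eta)\ge p(K,1)^{t/K+1}\exp(-C_\eta tK^{-1}\log K).$$

If $\bar\lambda$ denotes the upper limit of $-t^{-1}\log p(t,1)$, then by scaling

$$(1+\eta)^{-1/H}\bar\lambda\le K^{-1}\big(-\log p(K,1)+C_\eta\log K\big).$$

Take the lower limit as $K\to\infty$ and then let $\eta\to0$. This shows that the limit exists and is finite. It is positive because, by (2.2), the conditional probability that $|X_{j+1}|\le1$ given the path up to time $j$ is bounded away from one. □

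The following entropy argument is due to Kuelbs and Li [11].

LEMMA 2.3. *For $\varepsilon,M>0$ there is $\rho>0$ with the following property. For all large $t$, there is a deterministic family $\mathcal G$ of at most $e^{\varepsilon t}$ paths such that*

$$P\Big(\min_{g\in\mathcal G}\|X-g\|_t>\rho\Big)\le e^{-Mt}.$$

PROOF. Choose $\rho_0$ with $\lambda(\rho_0)<\varepsilon/2$ and put $S=\{\|x\|_t\le\rho_0\}$. Then $P(X\in S)\ge e^{-\varepsilon t/2}$ for large $t$. Take a maximal family in $\sqrt{\varepsilon t}\,\mathcal K$ whose mutual uniform distances exceed $2\rho_0$. The translates of $S$ by its members are disjoint, and by (2.4) each has probability at least $e^{-\varepsilon t}$. Hence the family has at most $e^{\varepsilon t}$ members.

Multiplying it by $n>1$ gives a $2n\rho_0$-net $\mathcal G$ of $n\sqrt{\varepsilon t}\,\mathcal K$. By (2.5),

$$P(X\notin S+n\sqrt{\varepsilon t}\,\mathcal K)\le\exp(-(n-1)^2\varepsilon t/2).$$

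It remains to take $n$ large and $\rho=(2n+1)\rho_0$. □

**3. Exit times.** Let $L_t(A)=\int_0^t\mathbf 1_A(X_s)\,ds$. For $0<u<h$, consider the grid $\Lambda(h,u)=\{u+jh:j\ge0\}\cap[0,t]$, and let $N_u(A)$ be the number of its points $s$ with $X_s\in A$. Then

$$L_t(A)=\int_0^hN_u(A)\,du.\tag{3.1}$$

If $L_t(A)\le\theta ht/2$, then $N_u(A)\le\theta t$ for at least half of the offsets $u$. By Fubini's theorem,

$$P(L_t(A)\le\theta ht/2)\le2\sup_uP(N_u(A)\le\theta t).\tag{3.2}$$

We first show that discretizing time and discarding a few grid points hardly changes the cost of staying in a ball.

LEMMA 3.1. *Let $r,\varepsilon>0$. For every sufficiently small $h$ there is $\theta>0$ such that, for all large $t$ and all $u$,*

$$\sum_JP(|X_s|\le r,\ s\in J)\le e^{-(\lambda(r)-\varepsilon)t},$$

*where the sum is over the sets $J\subset\Lambda(h,u)$ that omit at most $\theta t$ points.*

PROOF. Choose $\eta>0$ with $\lambda(r+\eta)\ge\lambda(r)-\varepsilon/6$, and let $J^c=\Lambda(h,u)\setminus J$. By (2.3),

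$$p(t,r+\eta)\ge P(|X_s|\le r,\ s\in J)\,P(|X_s|\le r,\ s\in J^c)\,p(h,\eta)^{t/h+2}.$$

For small $h$, the last factor is at least $e^{-\varepsilon t/6}$ by (2.1).

To bound the middle factor, use (2.9) with radius $r/2$, and require in addition that $|X_s-X_{K\lfloor s/K\rfloor}|\le r/2$ for $s\in J^c$. By (2.3), this factor is at least

$$\exp\big(-C_rt(K^{-1}+\theta)\log K\big).$$

This exceeds $e^{-\varepsilon t/6}$ if $K$ is large and then $\theta$ is small. Decreasing $\theta$ further, there are at most $e^{\varepsilon t/6}$ sets $J$. The result follows from Lemma 2.2. □

The next result is a Faber–Krahn inequality. It allows the process to leave the set for a short time, and it involves only the local volume of the set.

PROPOSITION 3.2. *Let $r,\varepsilon>0$. There are $\theta,\rho,t_0>0$ such that*

$$P(L_t(U^c)\le\theta t)\le e^{-(\lambda(r)-\varepsilon)t}$$

*for all $t\ge t_0$ and all Borel sets $U$ with $\sup_x|U\cap B(x,\rho)|\le\omega_dr^d$.*

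PROOF. Take $h$ and $\theta_1$ from Lemma 3.1 with error $\varepsilon/3$. Take $\rho$ and $\mathcal G$ from Lemma 2.3 with parameters $\varepsilon/3$ and $M=\lambda(r)$. Then

$$P(N_u(U^c)\le\theta_1t)\le e^{-Mt}+\sum_{g\in\mathcal G}\sum_JP\big(X_s\in U\cap B(g_s,\rho),\ s\in J\big).$$

By (2.7) and Lemma 3.1, the double sum is at most $e^{-(\lambda(r)-2\varepsilon/3)t}$. We conclude by (3.2). □

We now prove stability. The weight in (2.8) forces a nearly optimal path to have nearly the diameter of the ball on most long time windows. The isodiametric inequality then identifies the set.

THEOREM 3.3. *Let $r>0$ and $\alpha\in(0,1)$. There are $\beta,\theta,t_0>0$ with the following property. If a Borel set $U$ satisfies*

$$|U|\le\omega_d(r+\beta)^d,\qquad\sup_x|U\cap B(x,r)|\le(1-\alpha)\omega_dr^d,\tag{3.3}$$

*then for all $t\ge t_0$,*

$$P(L_t(U^c)\le\theta t)\le e^{-(\lambda(r)+\beta)t}.$$

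PROOF. We proceed in three steps.

*Step* 1. We fix the scales. There is $\eta\in(0,r)$, depending only on $r$, $\alpha$ and $d$, such that the second condition in (3.3) implies

$$|U\cap S|\le\omega_d(r-\eta)^d\quad\text{whenever }\operatorname{diam}S\le2r+\eta.\tag{3.4}$$

Otherwise there would be sets $S_n$, each satisfying that condition, with diameters at most $2r+o(1)$ and volumes at least $\omega_dr^d-o(1)$. After translation, a subsequence of their closed convex hulls converges to a convex set of diameter at most $2r$ and volume at least $\omega_dr^d$. By the equality case of the isodiametric inequality, the limit is a ball of radius $r$. Then $S_n$ converges to this ball in measure, a contradiction.

Put $\varepsilon=(\lambda(r-\eta)-\lambda(r))/5$. Take $h$ and $\theta_1$ from Lemma 3.1 for radius $r-\eta$ and error $\varepsilon$. Take $\rho$ and $\mathcal G$ from Lemma 2.3 for $\varepsilon$ and $M=\lambda(r-\eta)$. Tile space by cubes of diameter $\eta/8$, and let $N$ bound the number of unions of tiles contained in any ball of radius $\rho+3r$. Choose multiples $K_0\le K$ of $h$ with

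$$\log N\le\varepsilon K_0,\qquad(2\rho+4r)K_0/K\le\eta/8.\tag{3.5}$$

Split $\Lambda(h,u)$ into windows $I_w=\Lambda(h,u)\cap[s_w,s_{w+1})$, where $s_w=u+wK_0$. For $s,s'\in I_w$ define

$$\ell_{s,s'}(x)=x_{s'}-x_s-\frac{s'-s}{K}(x_{s_w+K}-x_{s_w}).$$

These forms vanish on affine functions of time. Taylor's formula applied to $|s-s'|^{2H}$ shows that forms from windows $w$ and $w'$, evaluated at $X^1$, have covariance at most $C(1+|w-w'|)^{2H-4}$ in absolute value. Each window carries a bounded number of forms. By Schur's test, the covariance matrix of any subfamily has norm at most some $\Gamma$, independent of $t$ and $u$.

Set $\kappa=r\eta\theta_1h/(4\Gamma K_0)$, and choose

$$0<\beta<\min(\kappa/4,\varepsilon,\eta/16)\quad\text{with}\quad\lambda(r+\beta)\ge\lambda(r)-\kappa/4.$$

Apply Lemma 3.1 once more, for radius $r+\beta$ and error $\kappa/4$. This gives a mesh $h'$ with $h/h'$ an integer, and a constant $\theta'$, which we may take smaller than $\theta_1h/(8K_0)$.

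Fix $u\in(0,h')$. Let $E$ be the event that $X_s\in U$ at all but at most $\theta't$ points of $\Lambda(h',u)$. By (3.2), it suffices to bound $P(E)$ uniformly in $u$.

Call a window *regular* if $s_w+K\le t$ and $X_s\in U$ for all $s\in I_w\cup\{s_w+K\}$. Call it *wide* if $|\ell_{s,s'}(X)|>2r+\eta/2$ for some $s,s'\in I_w$. Let $E_1$ be the part of $E$ on which at least $\theta_1ht/(2K_0)$ regular windows are wide.

*Step* 2. We bound $P(E_1)$. Decompose according to the value $J$ of the set $\{s\in\Lambda(h',u):X_s\in U\}$. This value determines the regular windows, and their forms involve only times in $J$.

If $|x_s|\le r+\beta$ on $J$, then (3.5) bounds all these forms by $b=2r+\eta/4$. Each wide window contributes at least $r\eta$ to the sum in (2.8), so the exponential weight is at least $e^{\kappa t}$ on $E_1$. Proposition 2.1 and Lemma 3.1 yield

$$P(E_1)\le e^{-\kappa t}\sum_JP(|X_s|\le r+\beta,\ s\in J)\le e^{-(\lambda(r)+\kappa/2)t}.\tag{3.6}$$

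*Step* 3. On $E$, at most $2\theta't+K/K_0+1$ nonempty windows fail to be regular. Hence, on $E\setminus E_1$ and for large $t$, the union $J$ of the regular windows that are not wide omits at most $\theta_1t$ points of $\Lambda(h,u)$.

Suppose also that $\|X-g\|_t\le\rho$ with $g\in\mathcal G$. For each window in $J$, put $v_w=(g_{s_w+K}-g_{s_w})/K$. The points

$$X_s-(s-s_w)v_w,\qquad s\in I_w,$$

form a set of diameter at most $2r+\eta/2+2\rho K_0/K$, and one of them is $X_{s_w}$. The union $S_w$ of the tiles containing them has diameter at most $2r+\eta$ and lies in $B(g_{s_w},\rho+3r)$. Given $g$, there are at most $N$ possibilities for $S_w$.

For $s\in I_w$ we have

$$X_s\in U\cap\big(S_w+(s-s_w)v_w\big),$$

and this set has volume at most $\omega_d(r-\eta)^d$ by (3.4). We sum over $g$, $J$ and the sets $S_w$. By (2.7), Lemma 3.1 and (3.5),

$$P(E\setminus E_1)\le e^{-Mt}+e^{\varepsilon t}N^{t/K_0+1}e^{-(\lambda(r-\eta)-\varepsilon)t}\le(N+1)e^{-(\lambda(r)+2\varepsilon)t}.$$

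Together with (3.6) and (3.2), this proves the theorem with $\theta=\theta'h'/2$. □

In particular, if an open set of volume $\omega_dr^d$ is not a ball up to a null set, the tail of its exit time decays at an exponential rate strictly larger than $\lambda(r)$.

**4. Hitting times.** In the proofs we shrink space by a large factor $R$ and time by $R^{1/H}$. In these units $X$ is still a fractional Brownian motion, the horizon is $t=TR^{-1/H}$, the intensity is $\nu R^d$, and the traps have radius $a/R$.

We use a coarse graining in the spirit of Sznitman's enlargement of obstacles [19]; nearly empty boxes are used similarly in [1, 8]. Fix $\eta\in(0,\frac12)$. Tile space by cubes of side $\delta$, and divide each cube into $m=\lceil\sqrt d\,\delta R/a\rceil^d$ equal cells. A cell is *occupied* if it contains a point of $\Pi$, in which case it lies inside a trap. For large $R$, the volume of a cell is between $c_1R^{-d}$ and $C_1R^{-d}$, where $c_1,C_1$ depend only on $a$ and $d$.

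A cube is *clear* if at most $\eta m$ of its cells are occupied. Different cubes are clear independently, with probability at most

$$\binom{m}{\lfloor\eta m\rfloor}e^{-(1-\eta)\nu R^d\delta^d}\le e^{-\nu_\eta R^d\delta^d},\qquad\nu_\eta=(1-\eta)\nu-\frac{\eta}{c_1}\log\frac e\eta.\tag{4.1}$$

Note that $\nu_\eta\to\nu$ as $\eta\to0$. Let $U_\infty$ be the union of all clear cubes.

LEMMA 4.1. *Let $\theta,M>0$.*

(i) *If $\delta$ is small enough, depending on $\eta$, $\theta$ and $M$, then for every $R$, $t$ and $\Pi$,*

$$P(\tau>t,\ L_t(U_\infty^c)\ge\theta t)\le3e^{-Mt}.$$

(ii) *There are $v,C>0$ such that $P(L_t(A)\ge\theta t)\le Ce^{-Mt}$ for all $t$ and all Borel sets with $|A|\le v$.*

PROOF. For (i), put $h=\delta^{1/H}$. Condition on the path up to time $s-h$, and let $z$ be the conditional mean of $X_s$. By (2.2), there is $K$, independent of $\delta$, such that $|X_s-z|>K\delta$ has conditional probability at most $\theta/4$. On each cube meeting $B(z,K\delta)$, the conditional density varies by at most a factor $C_K\ge1$.

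Let $q$ be the conditional probability that $X_s$ is in a trap. Traps cover at least a fraction $\eta$ of every cube that is not clear. Hence the conditional probability that $X_s\notin U_\infty$ is at most $\theta/4+C_Kq/\eta$.

Set $b=\eta/(2C_K)$, so that $e^b-1\le2b$. The conditional expectation of

$$\mathbf 1_{\{X_s\text{ is not in a trap}\}}\exp\big(b\mathbf 1_{\{X_s\notin U_\infty\}}\big)$$

is then at most $1-q+2b(\theta/4+C_Kq/\eta)=1+b\theta/2$. Iterate along $\Lambda(h,u)$, bounding the first factor by $e^b$. Jensen's inequality in (3.1) gives

$$E\big[\mathbf 1_{\{\tau>t\}}\exp(bL_t(U_\infty^c)/h)\big]\le3\exp(b\theta t/(2h)).$$

The probability in (i) is thus at most $3\exp(-b\theta t/(2h))$, and it suffices to take $h$ small.

For (ii), take $h=1$ and $b=(M+1)/\theta$. By (2.2), the conditional expectation of $\exp(b\mathbf 1_A(X_s))$ is at most $1+Ce^b|A|$, which is at most $2$ if $|A|$ is small. The same iteration gives $Ee^{bL_t(A)}\le e^b2^t$, and (ii) follows. □

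Define $F(r)=\nu\omega_dr^d+\lambda(r)$. Its unique minimizer and its minimum are

$$r_*=\Big(\frac{\lambda}{Hd\,\nu\omega_d}\Big)^{H/(1+Hd)},\qquad\gamma(\nu)=(1+Hd)\,\nu\omega_dr_*^d.$$

THEOREM 4.2. *For all $d\ge1$, $H\in(0,1)$ and $a,\nu>0$,*

$$\lim_{T\to\infty}T^{-Hd/(1+Hd)}\log\mathbf P(\tau>T)=-\gamma(\nu).$$

PROOF. Take $R=T^{H/(1+Hd)}$, so that $t=R^d$, and write $\gamma=\gamma(\nu)$. The process survives if it stays in $B(0,r_*)$ and $\Pi$ has no point in $B(0,r_*+a/R)$. Hence

$$\mathbf P(\tau>t)\ge e^{-(\gamma+o(1))t}.\tag{4.2}$$

For the upper bound, fix $\varepsilon\in(0,1)$. Define $r_i$ by $\nu\omega_dr_i^d=i\varepsilon$ for $0\le i\le k$, where $k=\lceil(\gamma+3)/\varepsilon\rceil$. We choose the parameters in the following order.

- Take $\eta$ so small that $(\nu-\nu_\eta)\omega_dr_k^d\le\varepsilon$.
- Take $\theta$ so small that Proposition 3.2 holds with error $\varepsilon$ for $r_1,\dots,r_k$.
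- Take $\delta$ from Lemma 4.1(i) with $M=\gamma+2$.

Let $U$ be the union of the clear cubes meeting $B(0,t^2)$, and define $r_U$ by $|U|=\omega_dr_U^d$. Put $E=\{L_t(U^c)\le\theta t\}$. By (2.1) and Lemma 4.1(i), for large $t$,

$$\mathbf P(\{\tau>t\}\setminus E)\le e^{-(\gamma+1)t}.\tag{4.3}$$

A bounded number of cubes meeting $B(0,t^2)$ can be chosen in at most $t^C$ ways. Therefore (4.1) gives

$$\mathbb P(r_U\ge r)\le t^Ce^{-(\nu\omega_dr^d-\varepsilon)t},\qquad r\le r_k.\tag{4.4}$$

In particular, $\mathbb P(r_U\ge r_k)\le e^{-(\gamma+1)t}$ for large $t$. Applying Proposition 3.2 for fixed $\Pi$, we obtain

$$\mathbf P(E,\ r_{i-1}\le r_U\le r_i)\le t^Ce^{-(F(r_i)-3\varepsilon)t},\qquad1\le i\le k.\tag{4.5}$$

Since $F\ge\gamma$ and $\varepsilon$ is arbitrary, the theorem follows. □

The strategy used for (4.2) also describes the typical surviving path.

THEOREM 4.3. *Let $d\ge1$, $H\in(0,1)$ and $a,\nu>0$, and put $r_T=r_*T^{H/(1+Hd)}$. For every $\zeta>0$ there is $c>0$ such that the following holds for large $T$. Conditionally on $\{\tau>T\}$, with $\mathbf P$-probability at least $1-\exp(-cT^{Hd/(1+Hd)})$, there is $x\in\mathbb R^d$ for which*

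$$|W_T\,\triangle\,B(x,r_T)|\le\zeta r_T^d\qquad\text{and}\qquad L_T\big(B(x,r_T)^c\big)\le\zeta T.$$

PROOF. We keep the units of the previous proof, and write $W$ for the rescaled sausage and $v_*=\omega_dr_*^d$. Call an event *unlikely* if its conditional probability given survival is $O(e^{-ct})$ for some $c>0$. By (4.2), this holds if its intersection with $\{\tau>t\}$ has probability $O(e^{-(\gamma+c)t})$. It is enough to prove the two bounds with a fixed multiple of $\zeta$ in place of $\zeta$.

*Step* 1. For $0<\nu_1<\nu$, Theorem 4.2 and (1.2) give

$$E\big[e^{-\nu t|W|};\,|W|\ge v_*+\zeta\big]\le\exp\big(-t\,[\nu_1(v_*+\zeta)+\gamma(\nu-\nu_1)+o(1)]\big).$$

Since $\gamma'(\nu)=v_*$, taking $\nu_1$ small shows that $|W|\ge v_*+\zeta$ is unlikely.

*Step* 2. Let $v$ be given by Lemma 4.1(ii) for the time fraction $\zeta$ and $M=\gamma+1$. Choose $\alpha\in(0,1)$ with $2\alpha v_*\le\min(v,\zeta)$, and take $\beta$ from Theorem 3.3 for $r_*$ and $\alpha$. Choose $\beta_1\in(0,\min(\beta,r_*))$ so that

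$$|r-r_*|\le\beta_1\quad\Longrightarrow\quad\omega_d|r^d-r_*^d|\le\min(\alpha v_*,\beta/(2\nu)).$$

Repeat the proof of Theorem 4.2 with a small $\varepsilon<\beta/2$. In doing so, take $\theta\le\zeta$ small enough for Theorem 3.3, and take $\eta\le c_2\zeta/2$, where $c_2=1-e^{-\nu c_1}$.

The function $F$ is bounded away from $\gamma$ outside every neighborhood of $r_*$. Hence, for small $\varepsilon$, (4.3)–(4.5) show that $E^c$ and $\{|r_U-r_*|>\beta_1\}$ are unlikely. By (4.4) and Theorem 3.3, the probability that $E$ occurs, that $|r_U-r_*|\le\beta_1$, and that $U$ satisfies (3.3) with $r=r_*$ is at most

$$t^C\exp\big(-t\,[\nu v_*-\beta/2-\varepsilon+\lambda(r_*)+\beta]\big).$$

This event is therefore unlikely too. Outside these events there is a ball $B=B(x,r_*)$, determined by $U$, with

$$|B\setminus U|\le\alpha v_*,\qquad|U\setminus B|\le2\alpha v_*.\tag{4.6}$$

Lemma 4.1(ii), applied for fixed $\Pi$, shows that $L_t(U\setminus B)\ge\zeta t$ is unlikely. Hence, outside an unlikely event, $L_t(B^c)\le2\zeta t$.

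*Step* 3. Given the path and survival, $\Pi$ is a Poisson process of intensity $\nu t$ on the complement of $W$. The cells are then occupied independently. By concavity, a cell $Z$ is occupied with probability at least $c_2|Z\setminus W|/|Z|$.

If a cube $Q$ satisfies $|Q\setminus W|\ge\zeta|Q|$, its expected fraction of occupied cells is at least $2\eta$. By Hoeffding's inequality, it is clear with probability at most $e^{-2\eta^2m}\le e^{-ct}$. Only polynomially many cubes meet $B(0,t^2)$, so $|U\setminus W|>\zeta|U|$ is unlikely.

With (4.6), this gives $|B\setminus W|\le\zeta(1+2v_*)$ outside an unlikely event. Finally,

$$|W\triangle B|=2|B\setminus W|+|W|-v_*,$$

and Step 1 completes the proof. □

For the quenched problem, the process must be able to travel between the traps. Tile space, in the original units, by boxes of side $4a$, and call a box *open* if it contains no point of $\Pi$. We assume

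(H) $d\ge2$, and $e^{-\nu(4a)^d}$ exceeds the critical probability of site percolation on $\mathbb Z^d$.

We use the following standard facts on supercritical percolation.

- There is a unique infinite cluster of open boxes. A given box lies in a finite cluster of diameter at least $n$ with probability at most $Ce^{-cn}$ [10].
- Two boxes at distance $n$ are connected, but only by paths longer than $Cn$, with probability at most $Ce^{-cn}$ [2].
- The complement of the traps has at most one unbounded component [14].

The first two facts are usually stated for bonds and hold equally for sites.

THEOREM 4.4. *Assume* (H), *and put $\chi=\min(1,H+\frac12)$. Then, $\mathbb P$-almost surely on the event that the origin lies in the unbounded component of the complement of the traps,*

$$\lim_{T\to\infty}\frac{(\log T)^{1/(Hd)}}{T}\log P(\tau>T)=-\lambda\Big(\frac{\nu\omega_d}{\chi d}\Big)^{1/(Hd)}.$$

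PROOF. Take $R=(\log T)^{1/d}$ and $t=TR^{-1/H}$. The asserted limit is $-\lambda(r_0)$, where $\nu\omega_dr_0^d=\chi d$. Since $P(\tau>T)$ is monotone, it suffices to prove each bound along the sequences $T=q^n$, with rational $q>1$.

*Step* 1. We prove the upper bound. First, almost surely for large $n$,

$$P(\tau>T,\ \|X\|_T>T^\chi)\le Ce^{-cT}.\tag{4.7}$$

For $H\le\frac12$, this is (2.1). For $H>\frac12$, a sausage reaching distance $T$ has volume at least $cT$, so the $\mathbb P$-expectation of the left-hand side is at most $e^{-c\nu T}$. Markov's inequality and the Borel–Cantelli lemma then give (4.7). Since $t=o(T)$, these paths are negligible.

Pass to the rescaled units, and fix $r>r_0$ and $\varepsilon>0$. Choose $\eta$ with $\nu_\eta\omega_dr^d>\chi d$. Take $\theta$ and $\rho$ from Proposition 3.2, and then $\delta$ from Lemma 4.1(i) with $M=\lambda(r)$. Let $U$ be the union of the clear cubes meeting $B(0,T^\chi/R)$.

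Every ball of radius $\rho$ that meets $U$ is contained in one of $O(T^{\chi d})$ fixed balls of radius $\rho+\sqrt d$. Each of these meets a bounded number of cubes. By (4.1),

$$\mathbb P\Big(\sup_x|U\cap B(x,\rho)|>\omega_dr^d\Big)\le CT^{\chi d-\nu_\eta\omega_dr^d},$$

which is summable along $T=q^n$. Proposition 3.2, Lemma 4.1(i) and (4.7) now bound the survival probability by $Ce^{-(\lambda(r)-\varepsilon)t}$ for all large $n$. Let $r\downarrow r_0$ and $\varepsilon\downarrow0$.

*Step* 2. We return to the original units and find an accessible clearing. Fix $r<r_0$, choose $\chi'<\chi$ with $\nu\omega_dr^d<\chi'd$, and put $D=T^{\chi'}$.

In the annulus $D\le|y|\le2D$, select at least $cD^d(\log T)^{-2d}$ centers of boxes, at mutual distances at least $C(\log T)^2$. For each such $y$, consider the event that $B(y,rR+a)$ contains no point of $\Pi$ and that the box of $y$ is joined by open boxes to distance $(\log T)^2$.

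These events are independent. By the Harris–FKG inequality, each has probability at least

$$c\exp\big(-\nu\omega_d(rR+a)^d\big)=T^{-\nu\omega_dr^d+o(1)}.$$

Thus, almost surely for large $n$, one of them occurs. By the percolation estimates and the Borel–Cantelli lemma, the corresponding $y$ belongs to the infinite cluster. It is also joined to any fixed box of that cluster by an open path of length $O(D)$.

A polygonal line through the centers of adjacent open boxes stays at distance at least $a$ from the traps. By uniqueness of the unbounded component, the origin can be joined to the infinite cluster by a fixed polygonal line avoiding the traps. We obtain a line from $0$ to $y$, of length at most $CD$, at distance at least $b$ from the traps. Here $b\in(0,1]$ depends on $\Pi$ but not on $T$.

*Step* 3. Since $\chi'<\min(1,H+\frac12)$, we can choose $\chi''\in(\chi',1)$ with $2\chi'-2H\chi''<1$. Put $S=T^{\chi''}$. Consider the path that waits at $0$ until time $1$, follows the line at constant speed until time $S$, and then stays at $y$. Its speed is at most $CD/S$, hence at most $1$ for large $T$.

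Mollify this path with a kernel supported in $[-b/2,b/2]$. The resulting path $g$ stays at distance at least $b/2$ from the traps and equals $y$ after time $S+1$. Moreover,

$$\|g'\|_{L^1}\le CD,\qquad\|g'\|_{L^2}^2+\|g''\|_{L^2}^2\le CD^2/S.$$

The spectral representation of $X$ gives

$$\|g\|_{\mathcal H}^2\le C\int_{\mathbb R}|\widehat{g'}(\xi)|^2|\xi|^{2H-1}\,d\xi.$$

For $|\xi|\le1/S$, we use the $L^1$ bound. For $|\xi|>1/S$, we use $|\xi|^{2H-1}\le S^{1-2H}+1+\xi^2$ and Plancherel's theorem. It follows that

$$\|g\|_{\mathcal H}^2\le C\big(D^2S^{-2H}+D^2/S\big)=o(t).$$

The process survives if $\|X-g\|_{S+1}\le b/4$ and $\|X-g\|_T\le rR$. By (2.3), (2.4) and Lemma 2.2,

$$P(\tau>T)\ge e^{-\|g\|_{\mathcal H}^2/2}\,p(S+1,b/4)\,p(T,rR)=e^{-(\lambda(r)+o(1))t}.$$

Letting $r\uparrow r_0$ completes the proof. □

REMARK 4.5. For $H=\frac12$, the constant $\lambda$ is the principal Dirichlet eigenvalue of $-\frac12\Delta$ in the unit ball. Theorems 4.2 and 4.4 then give the constants of [9] and [19]. For other values of $H$, we have no closed formula for $\lambda$.

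REMARK 4.6. Theorem 4.2 also gives the lower deviations of the sausage. For every $x>0$,

$$\lim_{T\to\infty}T^{-Hd/(1+Hd)}\log P\big(|W_T|\le xT^{Hd/(1+Hd)}\big)=-\lambda(\omega_d/x)^{1/(Hd)}.$$

The lower bound follows by keeping the process in a ball. The upper bound follows from Chebyshev's inequality, with $\nu$ chosen so that $\omega_dr_*^d=x$.

REMARK 4.7. Theorem 4.3 controls volume and occupation time. We have not proved that the entire path stays in a ball of radius $(1+o(1))r_T$, as it does for Brownian motion in $d\ge2$ [17, 19]. Condition (H) is used only for the lower bound in Theorem 4.4, and we have not extended that bound to all densities at which the complement of the traps percolates.
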